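\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Condition}[Theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\so}{\mathfrak{so}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\sS}{\mathsf S}

\begin{document}

\title[Adaptive inversion of non-Abelian X-ray transforms]{Adaptive Minimax Inversion of Noisy Non-Abelian X-Ray Transforms}
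\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A matrix field $\Phi:M\to\so(n)$ on a simple surface is to be recovered from $N$ noisy point evaluations of its scattering data $C_\Phi$. Monard, Nickl and Paternain proved that a posterior mean converges at an algebraic rate, provided that $\Phi$ has more than three derivatives and that the Gaussian prior is tuned to this regularity and shrunk as $N$ grows.

We exhibit one prior, independent of $N$ and of the regularity of $\Phi$, whose posterior mean attains the minimax rate $N^{-\alpha/(2\alpha+3)}$ in $L^2(M)$ on every ball of $C^\alpha(M)$, for every $\alpha>0$. There is no logarithmic loss and no condition at the boundary. The prior is a Whittle--Mat\'ern field of random smoothness whose far tails are damped.

The proof rests on a new estimate for fields that are merely continuous: on compact subsets of $C(M)$, the $L^2$ distance between scattering data is equivalent to the $L^2$ distance between linear X-ray transforms.
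\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Non-Abelian X-ray transforms}

Let $(M,g)$ be a simple surface, that is, a compact surface with strictly convex boundary, no conjugate points and no trapped geodesics. Its maximal geodesics $\gamma:[0,\tau]\to M$ are parametrised by their initial data in $\partial_+SM$, the set of inward unit vectors at $\partial M$. For a continuous matrix field $\Phi$ on $M$, solve
\[
\dot U+\Phi(\gamma(t))U=0,\qquad U(\tau)=\id,
\]
and put $C_\Phi(\gamma)=U(0)$. The map $\Phi\mapsto C_\Phi$ is the non-Abelian X-ray transform. It is injective on smooth skew-Hermitian fields \cite{PSU12}, and on all smooth complex fields \cite{PS}. For $\so(3)$-valued fields it models polarimetric neutron tomography, see \cite[Section 1.2]{MNP}.

The statistical version of the problem was introduced by Monard, Nickl and Paternain. They observe $N$ noisy values of $C_{\Phi_0}$, as in Section \ref{obs}, and prove the following.

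\begin{Theorem}[{\cite[Theorem 3.2 and Remark 3.3]{MNP}}]\label{old}
Let $\alpha>\beta+1>3$. Let $\Pi'$ be a centred Gaussian measure carried by a separable subspace of $C^\beta(M)$, whose reproducing kernel Hilbert space $\cH$ embeds into $H^\alpha(M)$. Take as prior for the entries of $\Phi$ independent draws from $\Pi'$ multiplied by $N^{-1/(2\alpha+2)}$. If $\Phi_0\in C^\alpha\cap\cH$, the posterior mean converges to $\Phi_0$ in $L^2(M)$, in probability, at the rate $N^{-\eta}$ whenever
\[
\eta<\frac{\alpha}{2\alpha+2}\cdot\frac{\bar\beta-1}{\bar\beta}\quad\text{for some integer }\bar\beta\in(1,\beta).
\]
\end{Theorem}

By analogy with the Radon transform, they conjecture that the optimal exponent is $\alpha/(2\alpha+3)$. Apart from the value of $\eta$, the theorem has three limitations. The prior is tuned to $\alpha$, which is unknown in practice. The prior has to shrink with $N$. And rough fields are excluded. Our main result removes all three, and has the conjectured exponent.

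\begin{Theorem}
There is an explicit prior on $C(M,\so(n))$, not depending on $N$, whose posterior mean $\bar\Phi_N$ satisfies
\[
\sup_{\|\Phi_0\|_{C^\alpha}\le R}E^N_{\Phi_0}\|\bar\Phi_N-\Phi_0\|^2_{L^2(M)}\le C_{\alpha,R}\,N^{-2\alpha/(2\alpha+3)}
\]
for all $\alpha>0$, $R>0$ and $N\geq1$. For no $\alpha$ and $R$ can any estimator do better by more than a constant factor.
\end{Theorem}

The precise statements are Theorems \ref{main} and \ref{lower}. The prior is a mixture of Gaussian measures multiplied by a fixed positive weight that damps its tails. We do not know whether the weight can be dropped, see Remark \ref{open}. The analytic input is Theorem \ref{stab}.

\subsection{The statistical observation scheme}\label{obs}

We keep the model of \cite{MNP}. Let $d\Sigma^2$ be the product of arc length and angle on $\partial_+SM$, and let $\lambda$ be $d\Sigma^2$ normalised to mass one. For $\Phi\in C(M,\so(n))$, $n\ge2$, the data $D_N=(Y_i,(X_i,V_i))_{i\le N}$ are
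\begin{equation}\label{model}
Y_i=C_\Phi(X_i,V_i)+\mathcal E_i,\qquad i=1,\dots,N.
\end{equation}
Here the $(X_i,V_i)$ have law $\lambda$, the entries of the $n\times n$ matrices $\mathcal E_i$ are $N(0,\sigma^2)$ with $\sigma>0$ known, and all these variables are independent. We write $P^N_\Phi$ and $E^N_\Phi$ for the law of $D_N$ and its expectation, and
\[
\ell_N(\Phi)=-\frac1{2\sigma^2}\sum_{i\le N}|Y_i-C_\Phi(X_i,V_i)|^2 .
\]
A prior $\Pi$ gives the posterior $d\Pi(\Phi|D_N)\propto e^{\ell_N(\Phi)}d\Pi(\Phi)$ and the posterior mean $\bar\Phi_N=\int\Phi\,d\Pi(\Phi|D_N)$.

\subsection{Function spaces and notation}

Matrices carry the Frobenius norm $|\cdot|$. We fix a smooth embedding of $M$ into $(-\pi,\pi)^2$, and so into the torus $\T^2=\R^2/(2\pi\mathbb Z)^2$. The H\"older spaces $C^\alpha(M)$ are the usual ones, up to the boundary. For $f\in L^2(M)$, $\|f\|_{-1/2}$ is the $H^{-1/2}(\R^2)$ norm of the extension of $f$ by zero. We also use
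\[
\|\Phi\|_{\log}=\|\Phi\|_\infty+\sup_{x\ne y}|\Phi(x)-\Phi(y)|\,\log\big(e+1/d_g(x,y)\big),
\]
which is weaker than every H\"older norm.

Let $If(\gamma)=\int_0^\tau f(\gamma(t))\,dt$ be the linear X-ray transform, acting entrywise, and put
\[
\|f\|_I=\|If\|_{L^2(\lambda)},\qquad d(\Phi,\Psi)=\|C_\Phi-C_\Psi\|_{L^2(\lambda)}.
\]
Finally, $\mu$ is the cosine of the angle between $v\in\partial_+SM$ and the inward normal, and $L^2_\mu=L^2(\partial_+SM,\mu\,d\Sigma^2)$.

\section{Results for the deterministic inverse problem}

Given $\epsilon_0>0$ and $L\ge1$, let $\cS(L)$ be the set of $\Phi\in C(M,\mathfrak u(n))$ such that
\[
\|\Phi\|_\infty\le L,\qquad |\Phi(x)-\Phi(y)|\le\epsilon_0\quad\text{whenever }d_g(x,y)\le1/L .
\]
Every compact subset of $C(M,\mathfrak u(n))$ lies in some $\cS(L)$.

\begin{Theorem}\label{stab}
Let $(M,g)$ be a simple surface. There are $\epsilon_0\in(0,1]$ and $C>0$, depending only on $(M,g)$, such that for all $L\ge1$ and $\Phi,\Psi\in\cS(L)$,
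\[
e^{-CL^2}\,\|I(\Phi-\Psi)\|_{L^2(\lambda)}\le\|C_\Phi-C_\Psi\|_{L^2(\lambda)}\le CL\,\|I(\Phi-\Psi)\|_{L^2(\lambda)} .
\]
\end{Theorem}

The classical estimate \eqref{scalar} for $I$ then gives:

\begin{Corollary}
For $\Phi,\Psi\in\cS(L)$ we have $\|\Phi-\Psi\|_{-1/2}\le e^{CL^2}\|C_\Phi-C_\Psi\|_{L^2(\lambda)}$. In particular $\Phi\mapsto C_\Phi$ is injective on $C(M,\mathfrak u(n))$.
\end{Corollary}

The estimate in \cite[Theorem 2.1]{MNP} requires $C^1$ fields and controls their $L^2$ distance by an $H^1$ norm of the data, which costs half a derivative. The closest sharp result we know is that of Bohr and Nickl \cite{BN}, which builds on \cite{Mon,MNP2}. It bounds from below the linearisation of $\Phi\mapsto C_\Phi$ at a class of smooth fields on the Euclidean disk, in a Sobolev scale defined by Zernike polynomials. Sharp estimates for linear transforms with smooth weights are in \cite{AS}.

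Like \cite{MNP}, we use the method of \cite{PSU12}: a Pestov identity, an auxiliary connection of large curvature, and a holomorphic integrating factor that removes this connection. Two further steps are needed here. First, we write the attenuation as a smooth part plus a small part, and absorb the small part under a threshold that does not depend on the smooth part. Second, the Pestov identity is an $H^1$ statement, whereas for continuous fields the transport solution is only controlled in $L^2$. We therefore apply the identity after a smoothing operator of order $-1$ that commutes with the geodesic vector field. The resulting commutator is not of lower order. We make it small by an angular localisation of the kind used in velocity averaging \cite{GLPS}.

\section{Adaptive Bayesian inversion}

\subsection{Main results}

Let $(e_m)_{m\in\mathbb Z^2}$ be the real trigonometric orthonormal basis of $L^2(\T^2)$, and $\langle m\rangle=(1+|m|^2)^{1/2}$. For $a>0$ let $\Pi_a$ be the law on $C(M,\so(n))$ of the restriction to $M$ of the periodic Whittle--Mat\'ern field
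\begin{equation}\label{matern}
\sum_{m\in\mathbb Z^2}\langle m\rangle^{-a-1}\,\xi_m\,e_m ,
\end{equation}
where the $\xi_m$ are independent standard Gaussian vectors in $\so(n)$. The series is almost surely H\"older continuous. Its reproducing kernel Hilbert space is $\cH_a=H^{a+1}(\T^2,\so(n))$.

\begin{Condition}\label{prior}
Let $\nu$ be a Borel probability measure on $(0,\infty)$. Let $W:[0,\infty)\to(0,1]$ be non-increasing, with $W(t)\le\exp(-\exp\exp t^2)$ for all large $t$. The prior $\Pi$ is the probability measure
\[
d\Pi(\Phi)\propto W(\|\Phi\|_{\log})\,d\Pi^\nu(\Phi),\qquad \Pi^\nu=\int\Pi_a\,d\nu(a).
\]
\end{Condition}

The measures $\Pi$ and $\Pi^\nu$ are mutually absolutely continuous. If $W=1$ on a long enough interval, they are as close in total variation as one wishes.

\begin{Theorem}\label{main}
Let $(M,g)$ be a simple surface and let $\Pi$ satisfy Condition \ref{prior}. Let $\alpha>0$ be such that
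\begin{equation}\label{nu}
\liminf_{t\downarrow0}\,t^{-1}\nu([\alpha,\alpha+t])>0 .
\end{equation}
For every $R>0$ there is $C$ such that, for all $N\geq 1$,
\[
\sup_{\|\Phi_0\|_{C^\alpha}\le R}E^N_{\Phi_0}\int\|\Phi-\Phi_0\|^2_{L^2(M)}\,d\Pi(\Phi|D_N)\le CN^{-2\alpha/(2\alpha+3)} .
\]
The same bound holds for $\sup_{\|\Phi_0\|_{C^\alpha}\le R}E^N_{\Phi_0}\|\bar\Phi_N-\Phi_0\|^2_{L^2(M)}$.
\end{Theorem}

If $\nu$ has a positive continuous density, for instance $e^{-a}$, then \eqref{nu} holds for every $\alpha>0$ at once. The theorem also covers the point mass at $\alpha$, that is, a damped Mat\'ern prior of fixed smoothness with no rescaling. A standard argument shows that the rate is optimal.

\begin{Theorem}\label{lower}
For all $\alpha,R>0$ there is $c>0$ such that, for all large $N$ and every estimator $\hat\Phi=\hat\Phi(D_N)$,
\[
\sup_{\|\Phi_0\|_{C^\alpha}\le R}E^N_{\Phi_0}\|\hat\Phi-\Phi_0\|^2_{L^2(M)}\ge cN^{-2\alpha/(2\alpha+3)} .
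\]
\end{Theorem}

\subsection{Remarks and discussion}

\begin{Remark}[Earlier work on adaptation]
For linear inverse problems, hyperpriors on the smoothness of a Gaussian series adapt up to slowly varying factors \cite{KSVZ}. For non-linear problems, the usual theory relies on a rescaling tuned to the true regularity \cite{MNP,GiN,N}, and this includes the X-ray results in \cite{Bo,BN,MNP2}.

The closest adaptive results are those of Giordano and Szab\'o \cite{GS}, which follow earlier ones in \cite{GiN}. They use randomly truncated Gaussian series and obtain rates with logarithmic factors, above a regularity threshold, with applications to the Darcy and Schr\"odinger problems. Their theory assumes stability constants of polynomial growth, which are not known for the present problem.

Our treatment of Gaussian measures follows the pattern of \cite{VZ}. The idea of excluding overly rough components of the prior by an upper bound on their small ball probabilities is taken from Rousseau and Szab\'o \cite{RS}.
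\end{Remark}

\begin{Remark}[The role of the damping]
The weight $W$ confines the posterior to fields with $\|\Phi\|_{\log}\le(\log\log N)^{1/2}$, on which the constants of Theorem \ref{stab} are $N^{o(1)}$. By itself this would give the rate only up to a factor $N^{o(1)}$. However, such a field is uniformly close to $\Phi_0$ as soon as it roughly fits the data, and near $\Phi_0$ the constants are bounded (Lemma \ref{local}). This step needs a stability estimate whose constants depend on no more than a modulus of continuity.
\end{Remark}

\begin{Remark}[What is not proved]\label{open}
We neither prove nor disprove Theorem \ref{main} for $W\equiv1$. The difficulty is that Theorem \ref{stab} does not exclude large fields whose scattering data are extremely close to $C_{\Phi_0}$. We also make no claim about Sobolev balls, or about the cost of computing $\bar\Phi_N$. The constant in Theorem \ref{main} obtained from our proof grows very fast with $R$.
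\end{Remark}

\section{Proofs}

\subsection{Geometric preliminaries}\label{prelim}

General references for this subsection are \cite{PSU23} and \cite[Section 5]{MNP}.

Embed $M$ in the interior of a simple surface $M_1$. Each geodesic of $M_1$ meets $M$ in at most one segment. Fix a compact set $M'\subset M_1^{\rm int}$ whose interior contains $M$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(SM_1)$, with the Liouville measure.

Let $X$ be the geodesic vector field, $V$ the vertical one, and $X_\perp=[X,V]$. Then $[V,X_\perp]=X$ and $[X,X_\perp]=-\kappa V$, where $\kappa$ is the curvature, and the three fields are formally skew-adjoint. In global isothermal coordinates on $M_1$, with $g=e^{2\omega}|dx|^2$ and $e_\theta=(\cos\theta,\sin\theta)$,
\begin{equation}\label{iso}
V=\partial_\theta,\qquad e^\omega X=e_\theta\cdot\nabla_x+\Gamma(x,\theta)\partial_\theta
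\end{equation}
for a smooth function $\Gamma$. We write $u=\sum_k u_k$ for the expansion into modes, $Vu_k=iku_k$. The field $X$ sends the mode $k$ to the modes $k\pm1$. Let $\sS_-$ and $\sS_+$ be the projections onto the modes $k\le-1$ and $k\ge0$. A function $u$ is \emph{holomorphic} if $\sS_-u=0$.

\smallskip\noindent\emph{Flat coordinates.}
Describe a point of $SM_1^{\rm int}$ by the time $t$ since its geodesic entered $M_1$, the arc length parameter of the entry point, and the sine of the entry angle. By Santal\'o's formula, this identifies $SM_1^{\rm int}$ with an open subset of a flat three-torus $\T$, so that $X=\partial_t$ and the Liouville measure is Lebesgue measure.

\smallskip\noindent\emph{The index form.}
Since $M_1$ has no conjugate points, there is $c>0$ such that, for every smooth skew-Hermitian $A$ on $SM_1$ and every $q\in C_c^\infty(SM_1^{\rm int},\C^m)$,
\begin{equation}\label{index}
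\|(X+A)q\|^2-(\kappa q,q)\ge c\big(\|(X+A)q\|^2+\|q\|^2\big).
\end{equation}
The constant does not depend on $A$, because along each geodesic $X+A$ is unitarily conjugate to $d/dt$.

\smallskip\noindent\emph{A holomorphic integrating factor.}
Fix a real one-form $\varphi$ on $M_1$ with $d\varphi$ equal to the area form, and view it as a function on $SM_1$. Then $V^2\varphi=-\varphi$ and $XV\varphi+X_\perp\varphi=1$. By \cite{SU,PSU12} there is a holomorphic $w\in C^\infty(SM_1)$ with $Xw=-i\varphi$.

\smallskip\noindent\emph{Transport estimates.}
Strict convexity gives $\tau\le C\mu$ on $\partial_+SM$. Let $\Theta$ be bounded and skew-Hermitian, and let $(X+\Theta)u=-F$ on $SM$, with $u=0$ at the exit points. Then $|u|$ is at most the integral of $|F|$ along the geodesic. So the Cauchy--Schwarz inequality and Santal\'o's formula give
\begin{equation}\label{transport}
\|u|_{\partial_+SM}\|_{L^2(\lambda)}\le C\|F\|_{L^2(SM)},
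\end{equation}
as in \cite[Lemma 5.2]{MNP}. Finally, for $f\in L^2(M)$,
\begin{equation}\label{scalar}
C^{-1}\|f\|_{-1/2}\le\|If\|_{L^2_\mu}\le C\|f\|_{-1/2},\qquad\text{and so}\qquad\|f\|_{-1/2}\le C\|f\|_I .
\end{equation}
Indeed $\|If\|^2_{L^2_\mu}=(\mathcal Nf,f)_{L^2(M_1)}$, where $\mathcal N$ is the normal operator of $M_1$. It is a pseudodifferential operator of order $-1$ with positive principal symbol, and it is injective on distributions supported in $M$ (see \cite{StU} and \cite[Chapter 8]{PSU23}). The upper bound follows, and the lower bound follows from G\aa rding's inequality and compactness.

\subsection{Stability estimate: proof of Theorem \ref{stab}}

In this subsection, norms of matrix-valued attenuations are operator norms. Constants depend only on the geometry and on fixed cut-off functions.

\subsubsection{The main estimate, and how it implies Theorem \ref{stab}}

\begin{Proposition}\label{key}
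There are $\epsilon_1\in(0,1)$ and $C>0$ with the following property. Let $L\ge1$ and $\Theta=\Theta_1+\Theta_2:M_1\to\C^{m\times m}$, where $\Theta_1$ is smooth and skew-Hermitian, $\Theta_2$ is measurable, and
\[
\|\Theta_1\|_{C^1}\le L,\qquad\|\Theta_1\|_{C^2}\le L^2,\qquad\|\Theta_2\|_\infty\le\epsilon_1 .
\]
If $u\in C^\infty(SM_1,\C^m)$ is supported in $SM'$ and $(X+\Theta)u=f+F$, with $f\in L^2(M_1)$ and $F\in L^2(SM_1)$, then $\|u\|\le e^{CL^2}\|F\|$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{stab}]
Put $\epsilon_0=\epsilon_1/2$ and $f=\Phi-\Psi$, and let $\Theta$ act on $\C^{n\times n}$ by $\Theta U=\Phi U-U\Psi$. It is skew-Hermitian. Let $u^\Theta$ solve $(X+\Theta)u^\Theta=-f$ on $SM$ and vanish at the exit points, and write $I_\Theta f=u^\Theta|_{\partial_+SM}$. If $U_\Phi$ and $U_\Psi$ are the unitary solutions that define $C_\Phi$ and $C_\Psi$, then $u^\Theta=U_\Phi U_\Psi^{-1}-\id$. This is the pseudo-linearisation of \cite[Lemma 5.5]{MNP}, and it gives $d(\Phi,\Psi)=\|I_\Theta f\|_{L^2(\lambda)}$. We claim that
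\begin{equation}\label{interior}
\|u^\Theta\|_{L^2(SM)}\le e^{CL^2}\|I_\Theta f\|_{L^2(\lambda)} .
\end{equation}

Extend $\Theta$ to the plane of the isothermal coordinates by composing it with a Lipschitz retraction onto $M$. Let $\Theta_1$ be its mollification at scale $c/L$, with $c$ small. Since $\Phi,\Psi\in\cS(L)$, we have $\|\Theta-\Theta_1\|_\infty\le2\epsilon_0$, $\|\Theta_1\|_{C^1}\le CL$ and $\|\Theta_1\|_{C^2}\le CL^2$.

Extend $f$ by zero, and let $\tilde u$ solve the same transport problem on $SM_1$. Then $\tilde u=u^\Theta$ on $SM$. Outside $SM$, $|\tilde u|$ equals $|I_\Theta f|$ on the part of a geodesic that precedes its entry into $M$, and vanishes elsewhere. Take $\chi_0\in C_c^\infty((M')^{\rm int})$ equal to $1$ on $M$. Then
\[
(X+\Theta)(\chi_0\tilde u)=-f+(X\chi_0)\tilde u,\qquad\|(X\chi_0)\tilde u\|\le C\|I_\Theta f\|_{L^2_\mu}.
\]
Mollifying in the flat coordinates gives smooth $u^j$, supported in $SM'$, with $u^j\to\chi_0\tilde u$ and $Xu^j\to X(\chi_0\tilde u)$ in $L^2$. Apply Proposition \ref{key} to $u^j$, with $CL$ in place of $L$ and $F=(X+\Theta)u^j+f$. In the limit we obtain \eqref{interior}.

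Let $u^0$ be the solution for the attenuation $0$, so that $u^0|_{\partial_+SM}=If$. We have
\[
X(u^\Theta-u^0)=-\Theta u^\Theta,\qquad (X+\Theta)(u^\Theta-u^0)=-\Theta u^0 .
\]
Hence \eqref{transport} gives
\[
\|I_\Theta f-If\|_{L^2(\lambda)}\le CL\min\big(\|u^\Theta\|_{L^2(SM)},\|u^0\|_{L^2(SM)}\big).
\]
The lower bound of the theorem follows from \eqref{interior}. The upper bound follows from \eqref{interior} for the attenuation $0$, for which $L=1$ is allowed.
\end{proof}

\subsubsection{An energy inequality}

Let $\Theta_1$ be as in Proposition \ref{key}. For $s\ge1$ put
\[
G=X+is\varphi+\Theta_1,\qquad G_\perp=[G,V]=X_\perp-isV\varphi,
\]
\[
\cM(z)=\|Gz\|+\|G_\perp z\|+\|Vz\|+s^{1/2}\|z\| .
\]
Let $Q$ be the projection onto the modes $k\notin\{0,-1\}$.

\begin{Lemma}\label{pestov}
There are $C_*\geq1$ and $C$ such that, with $s=C_*L^2$, every $z\in C_c^\infty(SM_1^{\rm int},\C^m)$ satisfies
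\[
\cM(z)\le C\big(\|VQGz\|+s\|\sS_+z\|\big).
\]
\end{Lemma}

\begin{proof}
We have $[V,G_\perp]=G-\Theta_1$ and $[G,G_\perp]=-\kappa V-is-X_\perp\Theta_1$. Therefore
\[
GVVG-VGGV=-G^2+G\Theta_1+(\kappa V+is+X_\perp\Theta_1)V .
\]
Applying this to $z$ and pairing with $z$ gives the Pestov identity of \cite{PSU12}:
\begin{multline*}
\|GVz\|^2-(\kappa Vz,Vz)+s(iVz,z)\\
=\sum_k(k^2-1)\|(Gz)_k\|^2+\operatorname{Re}(\Theta_1z,Gz)-\operatorname{Re}((X_\perp\Theta_1)Vz,z).
\end{multline*}
Write $\mathcal P=\|VQGz\|$, $\mathcal Z=\|\sS_+z\|$ and $\mathcal Y^2=\|GVz\|^2+\|Vz\|^2+\|(Gz)_0\|^2$. The sum over $k$ is at most $\mathcal P^2-\|(Gz)_0\|^2$, and
\[
(iVz,z)=-\sum_k k\|z_k\|^2\ge\|z\|^2-\mathcal Z^2-\mathcal Y\mathcal Z .
\]
With \eqref{index} we obtain
\begin{equation}\label{p1}
c\mathcal Y^2+s\|z\|^2\le\mathcal P^2+s\mathcal Z^2+s\mathcal Y\mathcal Z+CL\|z\|\big(\|Gz\|+\mathcal Y\big).
\end{equation}

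The only mode of $Gz$ not controlled by $\mathcal P+\mathcal Y$ is the mode $-1$. A direct computation gives
\[
(Gz)_{\pm1}=\mp\tfrac i2(GVz)_{\pm1}+\tfrac12\Theta_1z_{\pm1}+\big((X+is\varphi)z_0\big)_{\pm1}.
\]
Moreover $\|(Xz_0)_{1}\|=\|(Xz_0)_{-1}\|$, since $\partial z_0$ and $\bar\partial z_0$ have the same $L^2$ norm. So $\|(Gz)_{-1}\|\le\|(Gz)_1\|+C(\mathcal Y+L\|z\|+s\mathcal Z)$. Using also $G_\perp z=GVz-VGz$, we get
\begin{equation}\label{p2}
\|Gz\|+\|G_\perp z\|\le C\big(\mathcal P+\mathcal Y+L\|z\|+s\mathcal Z\big).
\end{equation}
Insert \eqref{p2} into \eqref{p1} and use Young's inequality:
\[
\tfrac c2\mathcal Y^2+(s-CL^2)\|z\|^2\le C\big(\mathcal P^2+s^2\mathcal Z^2\big).
\]
For $C_*$ large, this and \eqref{p2} prove the lemma.
\end{proof}

\subsubsection{Proof of Proposition \ref{key}}

Assume $\|\Theta_2\|_\infty\le\epsilon$, where $\epsilon\in(0,1)$ is chosen at the end. The constants in Steps 1--5 do not depend on $\epsilon$, $L$ or $m$. Put
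\begin{equation}\label{param}
s=C_*L^2,\qquad\delta=(\epsilon/s)^{1/2},\qquad h=\delta^4=\epsilon^2/s^2 .
\end{equation}
Fix $\chi,\chi_1\in C_c^\infty(M_1^{\rm int},[0,1])$ with $\chi=1$ near $M'$ and $\chi_1=1$ near $\operatorname{supp}\chi$. Then $\tilde V=\chi_1V$ and $\Xi=\chi_1(is\varphi+\Theta_1)$ are smooth on $\T$, and $\|\Xi\|_{C^2}\le Cs$. Below, $\nabla$, $H^{\pm1}$ and $\|\cdot\|$ refer to the flat torus $\T$.

\smallskip\noindent\emph{Step 1: the negative modes.}
Let $\zeta=\sS_-(e^{sw}u)$. We have $(G+\Theta_2)(e^{sw}u)=e^{sw}(f+F)$, and $e^{sw}f$ is holomorphic. So the modes $k\le-2$ of $(G+\Theta_2)\zeta$ are those of $e^{sw}F$, and its modes $k\ge1$ vanish. Thus
\begin{equation}\label{zeta}
G\zeta=r_0+r_{-1}+F_2,\qquad F_2=F_1-\Theta_2\zeta,\qquad\|F_1\|\le e^{Cs}\|F\|,
\end{equation}
where $r_l\in L^2$ has the single mode $l$. All these functions are supported in $SM'$. Our goal is to bound $\|\zeta\|$ by $\|F_1\|$.

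\smallskip\noindent\emph{Step 2: smoothing.}
Tensor \eqref{zeta} with a unit vector of $\C^2$. On $\T$ let $\cD=\sum_{j=1}^3\sigma_j\partial_j$, where the Pauli matrices $\sigma_j$ act on the factor $\C^2$. Then $\cD^*=-\cD$ and $\|\cD q\|=\|\nabla q\|$. Define
\[
J=(1+h\cD)^{-1},\qquad J'=1-J=h\cD J .
\]
These operators commute with $X=\partial_t$. They are contractions on $L^2$, and
\[
\|J'q\|=h\|\nabla Jq\|\le h\|\nabla q\|,\qquad\|Jq\|\le h^{-1}\|q\|_{H^{-1}} .
\]
For a smooth function $b$, scalar or acting on $\C^m$, we have $[b,J]=hJ(\cD b)J$. In particular $\|J(bq)\|\le C_b\|Jq\|$. Also $\|J\sigma_jq\|=\|Jq\|$. Now $[\tilde V,J]=hJ[\cD,\tilde V]J$, and $[\cD,\tilde V]=\sum\sigma_ib_{ij}\partial_j$ with fixed scalar functions $b_{ij}$. Therefore
\begin{equation}\label{comm}
\|[\tilde V,J]q\|\le C\|J'Jq\|\le C\|q\| .
\end{equation}

Put $y=J\zeta$, so that $\zeta=y+h\cD y$, and put $z=\chi y$ and $\cM=\cM(z)$. Suppose that $\psi\in C^\infty(\T)$ vanishes near $SM'$. Then $(1+h\cD)(\psi y)=h(\cD\psi)y$, and $y=-h\cD y$ on $\operatorname{supp}\psi$. Hence
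\begin{equation}\label{tail}
\|\psi y\|_{H^1}\le C_\psi h\|\nabla y\| .
\end{equation}
Expressing $\partial_j$ in the frame $X,X_\perp,V$ gives
\begin{equation}\label{frame}
\partial_jz=c_{j1}Gz+c_{j2}G_\perp z+c_{j3}Vz+b_jz,\qquad\|c_{jk}\|_\infty\le C,\quad\|b_j\|_{C^1}\le Cs .
\end{equation}
Thus $\|z\|_{H^1}\le Cs^{1/2}\cM$. We combine this with \eqref{tail} for $\psi=1-\chi$, and with $z-\zeta=-h\chi\cD y$ and $\sS_+\zeta=0$. For small $\epsilon$ we find
\begin{equation}\label{sizes}
\|y\|_{H^1}\le Cs^{1/2}\cM,\quad\|y-z\|_{H^1}\le C\cM,\quad\|\zeta\|\le Cs^{-1/2}\cM,\quad\|\sS_+z\|\le h\|y\|_{H^1}.
\end{equation}

\smallskip\noindent\emph{Step 3: the energy inequality for $z$.}
On $\operatorname{supp}\chi$ we have $G=\partial_t+\Xi$, so
\[
Gz=\chi J(r_0+r_{-1}+F_2)+h\chi J\big((\cD\Xi)y\big)+(X\chi)y .
\]
The last two terms have $H^1$ norm at most $Chs\|y\|_{H^1}$, by the bound on $\Xi$ and \eqref{tail}. For $l\in\{0,-1\}$ and $k\notin\{0,-1\}$ we have $|k|\le2|k-l|$. Since $\tilde Vr_l=ilr_l$, it follows that
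\[
\|VQ\chi Jr_l\|\le2\|(V-il)\chi Jr_l\|=2\|\chi[\tilde V,J]r_l\|\le C\|J'Jr_l\| .
\]
Lemma \ref{pestov}, \eqref{sizes} and $hs^{3/2}\le\epsilon^2$ now give
\begin{equation}\label{master}
\cM\le C\Big(\|\tilde VJF_2\|+\sum_{l\in\{0,-1\}}\|J'Jr_l\|+\epsilon^2\cM\Big).
\end{equation}

\smallskip\noindent\emph{Step 4: the rough part of the attenuation.}
Since $1=(1+J')J+J'^2$, we can write
\[
\zeta=\zeta'+\zeta'',\qquad\zeta'=\chi(1+J')y,\qquad\zeta''=h\chi J'\cD y .
\]
By \eqref{comm} and \eqref{sizes},
\[
\|V\zeta'\|+\|\zeta'\|\le C(\|\tilde Vy\|+\|y\|)\le C\cM .
\]
By \eqref{frame} and \eqref{sizes},
\[
h^{-1}\|\zeta''\|\le\|J'\cD y\|\le C\cM+h\sum_j\|\nabla(b_jz)\|\le C(1+hs^{3/2})\cM\le C\cM .
\]
The field $\Theta_2$ depends only on $x$, so it commutes with $V$. Hence \eqref{comm} gives
\[
\|\tilde VJ(\Theta_2\zeta')\|\le C\epsilon(\|V\zeta'\|+\|\zeta'\|).
\]
For the other terms we use $\|\tilde VJq\|\le Ch^{-1}\|q\|$. Altogether,
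\begin{equation}\label{rough}
\|\tilde VJF_2\|\le Ch^{-1}\|F_1\|+C\epsilon\cM .
\end{equation}

\smallskip\noindent\emph{Step 5: the two exceptional modes.}
Choose a smooth $\pi$-periodic function $\psi_\delta\ge0$, supported in $\{|\cos\theta|\le\delta^2\}$, with
\[
\int_0^{2\pi}\psi_\delta=1,\qquad\|\psi_\delta\|_{L^2}\le C\delta^{-1},\qquad\|\psi'_\delta\|_{L^2}\le C\delta^{-3}.
\]
Work in the isothermal coordinates, with the hat denoting the Fourier transform in $x$. For $l\in\{0,-1\}$ define an operator $T$, from functions of $(x,\theta)$ to functions of $x$, by
\[
\widehat{Tq}(\xi)=\int_0^{2\pi}\psi_\delta(\theta-\arg\xi)\,e^{-il\theta}\,\hat q(\xi,\theta)\,d\theta .
\]
The function $\psi_\delta$ has no odd modes, so $e^{il\theta}T(e^\omega(r_0+r_{-1}))=e^\omega r_l$. On the support of the integrand, $|e_\theta\cdot\xi|\le\delta^2|\xi|$. Write $|q|_p$ for the norm of $L^2_\theta H^p_x$. For every real $p$, the Cauchy--Schwarz inequality in $\theta$ gives
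\[
\|T(e_\theta\cdot\nabla_xq)\|_{H^p}\le C\delta|q|_{p+1},\quad\|T\partial_\theta q\|_{H^p}\le C\delta^{-3}|q|_p,\quad\|Tq\|_{H^p}\le C\delta^{-1}|q|_p .
\]

By \eqref{zeta}, $r_0+r_{-1}=X\zeta+\Xi\zeta-F_2$. Insert \eqref{iso} and apply $T$. With $\tilde T=\chi e^{-\omega}e^{il\theta}T$, we obtain $r_l=A_1\zeta+A_2\zeta-A_3F_2$, where
\[
A_1q=\tilde T\big(e_\theta\cdot\nabla_x(\chi q)\big),\quad A_2q=\tilde T\big(\Gamma\partial_\theta(\chi q)+e^\omega\Xi\chi q\big),\quad A_3q=\tilde T(e^\omega\chi q).
\]
Regard these as operators on $\T$. Then:
\begin{itemize}
\item $A_1$ has norm at most $C\delta$ from $H^1$ to $L^2$, and from $L^2$ to $H^{-1}$;
\item $A_2$ has norm at most $C(\delta^{-3}+s\delta^{-1})$ on $L^2$ and on $H^1$;
\item $A_3$ has norm at most $C\delta^{-1}$ on $L^2$.
\end{itemize}
Using $\zeta=y+h\cD y$ and \eqref{param}, we find
\begin{align*}
\|JA_1\zeta\|&\le\|A_1y\|+\|A_1\cD y\|_{H^{-1}}\le C\delta\|y\|_{H^1},\\
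\|J'A_2\zeta\|&\le h\|A_2y\|_{H^1}+h\|A_2\cD y\|\le Ch(\delta^{-3}+s\delta^{-1})\|y\|_{H^1}\le C\delta\|y\|_{H^1}.
\end{align*}
With \eqref{sizes}, this yields
\begin{equation}\label{modes}
\|J'Jr_l\|\le C\delta s^{1/2}\cM+C\delta^{-1}\big(\|F_1\|+\epsilon s^{-1/2}\cM\big)\le C\epsilon^{1/2}\cM+Ch^{-1}\|F_1\| .
\end{equation}

\smallskip\noindent\emph{Step 6: conclusion.}
By \eqref{master}, \eqref{rough} and \eqref{modes},
\[
\cM\le C\epsilon^{1/2}\cM+Ch^{-1}\|F_1\| .
\]
Fix $\epsilon=\epsilon_1$ so small that the first term on the right is absorbed. Then $\|\zeta\|\le e^{CL^2}\|F\|$. As $e^{-sw}$ is holomorphic, $\sS_-u=\sS_-(e^{-sw}\zeta)$, and so $\|\sS_-u\|\le e^{CL^2}\|F\|$. The complex conjugate equation satisfies the same hypotheses, which gives the same bound for the modes $k\ge1$ of $u$.

It remains to bound $u_0$. The mode $-1$ of the equation reads
\[
e^{-\omega-i\theta}\bar\partial u_0=F_{-1}-(Xu_{-2})_{-1}-\Theta u_{-1}.
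\]
So $\|\bar\partial u_0\|_{H^{-1}(\R^2)}\le e^{CL^2}\|F\|$. The function $u_0$ is supported in $M'$, so it is the Cauchy transform of $\bar\partial u_0$. The Cauchy transform maps $H^{-1}_{\rm comp}$ continuously to $L^2_{\rm loc}$. Hence $\|u_0\|\le e^{CL^2}\|F\|$, and the proposition is proved.
\qed

\subsection{Adaptation: proof of Theorem \ref{main}}

We take $\sigma=1$, since other values only change constants. From now on constants may depend on $M,g,n,\alpha,R,\nu$ and $W$. All statements are uniform over $\|\Phi_0\|_{C^\alpha}\le R$, and $N$ is large. For $b\ge0$ put
\[
K_b=N^{1/(2b+3)},\qquad\delta_b=K_b/\sqrt N=K_b^{-b-1/2},\qquad K=K_\alpha,\qquad\delta=\delta_\alpha .
\]
The target rate is $K^{-\alpha}=K^{1/2}\delta$. The space $\cH_b=H^{b+1}(\T^2,\so(n))$ is also used for $b=0$. When a function on $\T^2$ appears in a norm on $M$, its restriction is meant.

\subsubsection{The X-ray transform of oscillating fields}

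The measure $\lambda$ gives more weight to glancing geodesics than $\mu\,d\Sigma^2$ does, so \eqref{scalar} does not bound $\|f\|_I$ from above. The next lemma is a substitute.

\begin{Lemma}\label{osc}
Let $k\ge1$ and $f=\operatorname{div}\mathbf F$ on $M\subset\R^2$, where $\mathbf F\in C^1(M)$, $\|f\|_\infty\le1$ and $\|\mathbf F\|_\infty\le1/k$. Then $\|f\|_I\le Ck^{-1/2}$.
\end{Lemma}

\begin{proof}
Let $\rho\ge0$ be a smooth boundary defining function. A geodesic with $\mu\le t$ has length at most $Ct$. Along it, $\rho$ has bounded second derivative and vanishes at both ends. So the geodesic stays in $M_t=\{\rho\le C't^2\}$. For small $t$ this set is a smooth collar, and for the other $t\le1$ we put $M_t=M$. In both cases $M_t$ has area at most $Ct^2$.

Let $\|\phi\|_{H^{1/2}(\R^2)}\le1$, and split $\phi=\phi'+\phi''$ into frequencies below and above $k$. Then
\[
\|\phi''\|_{L^2}\le k^{-1/2},\qquad\|\nabla\phi'\|_{L^2}\le k^{1/2},\qquad\|\phi'\|_{L^2(\partial M_t)}\le C\|\phi'\|_{H^{3/4}}\le Ck^{1/4}.
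\]
Integrating by parts in the term with $\phi'$ gives $|\int_{M_t}f\phi|\le C(tk^{-1/2}+k^{-3/4})$. Hence, by \eqref{scalar},
\[
\int_{t/2<\mu\le t}|If|^2d\lambda\le\frac Ct\|1_{M_t}f\|^2_{-1/2}\le C\big(tk^{-1}+t^{-1}k^{-3/2}\big).
\]
The sum over dyadic $t\in[k^{-1/2},1]$ is at most $C/k$. On the remaining geodesics, $|If|\le C\mu\le Ck^{-1/2}$.
\end{proof}

We draw two consequences. First, $e_m=-|m|^{-2}\operatorname{div}\nabla e_m$ for $m\ne0$, so
\begin{equation}\label{em}
\|e_m\|_I\le C\langle m\rangle^{-1/2}.
\end{equation}
Second, extend $\Phi_0$ to $C^\alpha(\T^2)$. Its Littlewood--Paley piece at frequency $2^j$, $j\geq1$, has sup norm at most $C2^{-j\alpha}$, and it is the divergence of a field with sup norm at most $C2^{-j(\alpha+1)}$. Let $\Phi_*$ be the sum of the pieces with $2^j\le K$. Then
\begin{equation}\label{approx}
\|\Phi_0-\Phi_*\|_I\le C\delta,\quad\|\Phi_0-\Phi_*\|_\infty\le CK^{-\alpha},\quad\|\Phi_*\|_{\log}\le C,\quad\|\Phi_*\|_{\cH_a}\le CK
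\end{equation}
for all $0\le a\le\alpha+1/\log N$. The last bound uses $K^{1/\log N}\le e$.

\subsubsection{Gaussian estimates}

For $0\le b\le\alpha$ define a Hilbert norm on $L^2(M,\so(n))$ by
\[
\|f\|^2_{(b)}=\|f\|_I^2+1_{\{b\ge\alpha/2\}}K_b^{-1}\|f\|^2_{L^2(M)} .
\]
For $A>0$ consider the open subset of $C(M,\so(n))$
\[
\cF_b(A)=\big\{\Phi:\ \|\Phi_1\|_{\cH_b}<AK_b\text{ and }\|\Phi-\Phi_1\|_{(b)}<A\delta_b\text{ for some }\Phi_1\in\cH_b\big\}.
\]

\begin{Lemma}\label{gauss}
There are constants $A$ and $C$ such that, for all $b\in[0,\alpha]$ and all $a>0$ with $a\ge b$, the set $\cF_b=\cF_b(A)$ satisfies:
\begin{enumerate}
\item[(i)] $\Pi_a(\cF_b^c)\le e^{-K_b^2}$;
\item[(ii)] $\cF_b$ is covered by $e^{CK_b^2}$ sets of $\|\cdot\|_I$-diameter at most $6A\delta_b$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(iii)] $\Pi_a(\|\Phi\|_I\le C\delta_b)\ge e^{-CK_b^2}$.
\end{enumerate}
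\end{Lemma}

\begin{proof}
For any $a\geq b$, the quadratic form $N\|\cdot\|_{(b)}^2$ on $\cH_a$ is of trace class by \eqref{em}. Let $x_j^2$ be its eigenvalues and $(h_j)$ an orthonormal eigenbasis. Apply Hadamard's determinant inequality in the Fourier basis, and use \eqref{em} and $N=K_b^{2b+3}$. This gives
\begin{equation}\label{det}
\sum_j\log(1+x_j^2)\le C\sum_{m\in\mathbb Z^2}\log\Big(1+C\Big(\frac{K_b}{\langle m\rangle}\Big)^{2b+3}+C1_{\{b\ge\alpha/2\}}\Big(\frac{K_b}{\langle m\rangle}\Big)^{2b+2}\Big)\le C_0K_b^2 ,
\end{equation}
with $C_0\geq1$ independent of $a$ and $b$. For $a>0$, the field $\Phi=\sum_j g_jh_j$, with independent standard normal $g_j$, has law $\Pi_a$.

(i) Put $\Phi_1=\sum_{x_j>1}g_jh_j$. Since $\|\cdot\|_{\cH_b}\le\|\cdot\|_{\cH_a}$,
\[
\|\Phi_1\|^2_{\cH_b}+N\|\Phi-\Phi_1\|^2_{(b)}\le S:=\sum_j\min(1,x_j^2)\,g_j^2 .
\]
By \eqref{det}, $Ee^{S/4}=\prod_j(1-\frac12\min(1,x_j^2))^{-1/2}\le e^{C_0K_b^2}$. As $N\delta_b^2=K_b^2$, Markov's inequality proves (i) with $A^2=4(C_0+1)$.

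(ii) Take $a=b$. In the norm $\|\cdot\|_{(b)}$, the ball of radius $AK_b$ of $\cH_b$ is an ellipsoid with semi-axes $A\delta_bx_j$. By a volume comparison, its projection onto the axes with $x_j>1$ is covered by at most $\prod_{x_j>1}3x_j\le e^{2C_0K_b^2}$ balls of radius $A\delta_b$. The other axes contribute at most $A\delta_b$ to the radius, and so does $\Phi-\Phi_1$.

(iii) We have $E\exp(-\frac N2\|\Phi\|^2_{(b)})=\prod_j(1+x_j^2)^{-1/2}\ge e^{-C_0K_b^2/2}$. So the event $N\|\Phi\|_{(b)}^2\le2C_0K_b^2$ has probability at least $e^{-C_0K_b^2/2}-e^{-C_0K_b^2}$.
\end{proof}

The next lemma shows that rough components of the prior put little mass near any given field.

\begin{Lemma}\label{anti}
There are $c,k_0>0$ such that, if $0<a\le\alpha$, $k\ge k_0$ and $k^{2a+1}\eta^2\le c$, then
\[
\Pi_a(\|\Phi-\Phi_0\|_I\le\eta)\le e^{-ck^2}.
\]
\end{Lemma}

\begin{proof}
Choose $p\asymp k^2$ translates $\psi_1,\dots,\psi_p$ of a bump function at scale $1/k$, with disjoint supports in $M$ and unit $L^2$ norm. For $t\in\R^p$, the function $\psi_t=\sum t_i\psi_i$ satisfies $\|\psi_t\|_{H^r}\le Ck^r|t|$ for $0\le r\le\alpha+1$.

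Let $Z(\Phi)\in\R^p$ be the vector of inner products of the $\psi_i$ with one fixed coordinate of $\Phi$. By duality and \eqref{scalar},
\[
|Z(\Phi)-Z(\Phi_0)|^2\le Ck\|\Phi-\Phi_0\|_I^2 .
\]
Under $\Pi_a$ the vector $Z$ is centred Gaussian, and
\[
\operatorname{Var}(t\cdot Z)=\|\psi_t\|^2_{H^{-a-1}}\ge\|\psi_t\|_{L^2}^4\big/\|\psi_t\|^2_{H^{a+1}}\ge C^{-1}k^{-2a-2}|t|^2 .
\]
By Anderson's inequality, the probability in question is at most $\Pr(\chi^2_p\le Ck^{2a+3}\eta^2)$. For small $c$ this is at most $\Pr(\chi_p^2\le p/2)\le e^{-p/16}$.
\end{proof}

\subsubsection{Localisation and tests}

Let $t_N=(\log\log N)^{1/2}$ and $\cT_N=\{\Phi:\|\Phi\|_{\log}\le t_N\}$. Then $\Phi_0\in\cT_N$ for large $N$, and Condition \ref{prior} gives
\begin{equation}\label{damp}
\Pi(\cT_N^c)\le Ce^{-N}.
\end{equation}

\begin{Lemma}\label{local}
There are a constant $\Lambda_0$ and a sequence $1\le\Lambda_N=N^{o(1)}$ such that, for $\Phi,\Psi\in\cT_N$,
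\[
\Lambda^{-1}\|\Phi-\Psi\|_I\le d(\Phi,\Psi)\le\Lambda\|\Phi-\Psi\|_I
\]
holds with $\Lambda=\Lambda_N$. It holds with $\Lambda=\Lambda_0$ if moreover $d(\Phi,\Phi_0)$ and $d(\Psi,\Phi_0)$ are at most $\varrho_N:=(\Lambda_N\log N)^{-1}$.
\end{Lemma}

\begin{proof}
We have $\cT_N\subset\cS(L_N)$ with $L_N=e^{t_N/\epsilon_0}=(\log N)^{o(1)}$. So Theorem \ref{stab} gives the first claim.

Now let $\Phi\in\cT_N$ with $d(\Phi,\Phi_0)\le\varrho_N$, and put $f=\Phi-\Phi_0$. Then $\|f\|_{-1/2}\le C/\log N$ and $\|f\|_{\log}\le2t_N$. Let $x\in M$ and $\eta=(\log N)^{-1/2}$. Choose $\psi\ge0$ of integral one, supported in $M$ within distance $\eta$ of $x$, with $\|\psi\|_{H^{1/2}}\le C\eta^{-3/2}$. Comparing $f(x)$ with $\int f\psi$ gives
\[
|f(x)|\le\frac{Ct_N}{\log(1/\eta)}+\frac{C\eta^{-3/2}}{\log N}\longrightarrow0 .
\]
Thus $\|\Phi-\Phi_0\|_\infty\le\epsilon_0/4$ for large $N$.

Choose $L_0=L_0(\alpha,R)$ such that $\|\Phi_0\|_\infty\le L_0-1$ and $\Phi_0$ varies by at most $\epsilon_0/2$ over distances up to $1/L_0$. Then $\Phi\in\cS(L_0)$, and likewise for $\Psi$. Theorem \ref{stab} gives the second claim.
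\end{proof}

\begin{Lemma}\label{tests}
There is a constant $A'$ such that, for large $N$ and every $b\in[0,\alpha]$, some test $\phi_b=\phi_b(D_N)\in[0,1]$ satisfies
\[
E^N_{\Phi_0}\phi_b\le e^{-K_b^2},\qquad E^N_\Phi(1-\phi_b)\le e^{-K_b^2}\quad\text{for all }\Phi\in\cT_N\cap\cF_b\text{ with }d(\Phi,\Phi_0)\ge A'\delta_b .
\]
\end{Lemma}

\begin{proof}
The Hellinger distance between $P^1_\Phi$ and $P^1_\Psi$ is equivalent to $d(\Phi,\Psi)$, uniformly in $\Phi$ and $\Psi$ \cite[Lemma 5.14]{MNP}. So the tests of Le Cam and Birg\'e \cite[Appendix D]{GvdV} provide $c_0,c_1>0$ with the following property. For each $\Psi$ there is a test of $\Phi_0$ against $\{\Phi:d(\Phi,\Psi)\le c_1d(\Psi,\Phi_0)\}$ whose errors of both kinds are at most $\exp(-c_0Nd(\Psi,\Phi_0)^2)$.

Split the set of alternatives in the lemma into cells, using Lemma \ref{gauss}(ii) and according to whether $d(\Phi,\Phi_0)\le\varrho_N$ or not. There are at most $2e^{CK_b^2}$ cells. By Lemma \ref{local}, a cell of the first kind has $d$-diameter at most $6A\Lambda_0\delta_b$, which is at most $c_1A'\delta_b$ for large $A'$. A cell of the second kind has $d$-diameter at most $6A\Lambda_N\delta_b$. This is at most $c_1\varrho_N$ for large $N$, because $\delta_b\le N^{-1/6}$.

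So each cell can be tested with errors at most $e^{-c_0A'^2K_b^2}$. Take the maximum of these tests, with $A'$ large.
\end{proof}

\subsubsection{The prior mass condition}

Let $\mathcal L(\Phi)=e^{\ell_N(\Phi)-\ell_N(\Phi_0)}$.

\begin{Lemma}\label{evidence}
There is $C_1$ such that $P^N_{\Phi_0}\big(\int\mathcal L\,d\Pi<e^{-C_1K^2}\big)\le e^{-K^2}$.
\end{Lemma}

\begin{proof}
Let $a\in[\alpha,\alpha+1/\log N]$. By Anderson's inequality,
\[
\Pi_a(\|\Phi\|_{\log}\le C)\ge\Pi_\alpha(\|\Phi\|_{\log}\le C)\ge\tfrac12
\]
for large $C$. The Gaussian correlation inequality \cite{Ro} says that the measure of the intersection of two closed symmetric convex sets is at least the product of their measures. With Lemma \ref{gauss}(iii) for $b=\alpha$, it shows that
\[
\mathcal C=\{\Phi:\|\Phi\|_I\le C\delta,\ \|\Phi\|_{\log}\le C\}
\]
has $\Pi_a$-measure at least $e^{-CK^2}$. Put $\mathcal U=\Phi_*+\mathcal C$. By the Cameron--Martin theorem \cite[Corollary 2.6.18]{GN} and \eqref{approx},
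\[
\Pi_a(\mathcal U)\ge e^{-\|\Phi_*\|^2_{\cH_a}/2}\,\Pi_a(\mathcal C)\ge e^{-CK^2}.
\]
On $\mathcal U$ the norm $\|\Phi\|_{\log}$ is bounded. So the weight $W$ is bounded below there, and $d(\Phi,\Phi_0)\le C\delta$ by Theorem \ref{stab} and \eqref{approx}. By \eqref{nu}, our interval of values of $a$ has $\nu$-measure at least $c/\log N$. Hence $\Pi(\mathcal U)\ge e^{-CK^2}$.

Since $|C_\Phi-C_{\Phi_0}|^2\le4n$, for $\Phi\in\mathcal U$ we have
\[
E^N_{\Phi_0}\mathcal L(\Phi)^{-1}=\Big(\int e^{|C_\Phi-C_{\Phi_0}|^2}d\lambda\Big)^N\le e^{CNd(\Phi,\Phi_0)^2}\le e^{CK^2}.
\]
Jensen's inequality gives
\[
E^N_{\Phi_0}\Big(\int\mathcal L\,d\Pi\Big)^{-1}\le\Pi(\mathcal U)^{-2}\int_{\mathcal U}E^N_{\Phi_0}\mathcal L^{-1}\,d\Pi\le e^{CK^2},
\]
and Markov's inequality finishes the proof.
\end{proof}

\subsubsection{The contraction theorem}

\begin{Theorem}\label{contract}
There is $C$ such that, for all large $N$,
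\[
\sup_{\|\Phi_0\|_{C^\alpha}\le R}E^N_{\Phi_0}\,\Pi\big(\|\Phi-\Phi_0\|_{L^2(M)}>CK^{-\alpha}\,\big|\,D_N\big)\le Ce^{-K^2}.
\]
\end{Theorem}

\begin{proof}
Define $\alpha=b_0>b_1>\dots>b_{j_1}=0$ by $K_{b_j}=\min(2^jK,N^{1/3})$. Let $j_0\geq1$ be a constant, to be chosen, and put $b=b_{j_0}$. For large $N$ we have $j_0<j_1$ and $b\ge\alpha/2$. Set
\[
\phi=\max_{j_0\le j\le j_1}\phi_{b_j},\qquad\cG=\cT_N\cap\cF_b\cap\{\Phi:d(\Phi,\Phi_0)<A'\delta_b\}.
\]
Since $K_{b_j}\ge2^{j-1}K$, Lemma \ref{tests} gives $E^N_{\Phi_0}\phi\le Ce^{-K^2}$.

\smallskip\noindent\emph{The posterior concentrates on $\cG$.}
If $a\ge b$, Lemmas \ref{gauss}(i) and \ref{tests} give
\begin{equation}\label{smoothpart}
\int_{\cT_N\setminus\cG}E^N_\Phi(1-\phi)\,d\Pi_a(\Phi)\le2e^{-K_b^2}.
\end{equation}
If $0<a<b$, then $b_j\le a<b_{j-1}$ for some $j>j_0$. Apply the same two lemmas with $b_j$, and then Lemma \ref{local}, noting that $A'\delta_{b_j}\le\varrho_N$. We get
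\[
\int_{\cT_N}E^N_\Phi(1-\phi)\,d\Pi_a(\Phi)\le2e^{-K_{b_j}^2}+\Pi_a\big(\|\Phi-\Phi_0\|_I\le\eta\big),\qquad\eta=\Lambda_0A'\delta_{b_j}.
\]
Take $k=\vartheta K_{b_j}$ with $\vartheta\le1/2$. As $K_{b_j}\le2K_a$, we have $k^{2a+3}\le(2\vartheta)^3N$, and so $k^{2a+1}\eta^2\le8\vartheta(\Lambda_0A')^2$. Thus Lemma \ref{anti} applies for a small $\vartheta$ that does not depend on $j$ or $j_0$. Consequently
\begin{equation}\label{roughpart}
\int_{\cT_N}E^N_\Phi(1-\phi)\,d\Pi_a(\Phi)\le3e^{-c_2K_{b_j}^2}\le3e^{-c_2K_b^2},
\end{equation}
where $c_2\in(0,1]$ does not depend on $j_0$.

Integrate \eqref{smoothpart} and \eqref{roughpart} against $\nu$. Using $\Pi\le C\Pi^\nu$ and \eqref{damp}, we obtain
\[
\int_{\cG^c}E^N_\Phi(1-\phi)\,d\Pi(\Phi)\le C\big(e^{-N}+e^{-c_24^{j_0}K^2}\big).
\]
Now fix $j_0$ with $c_24^{j_0}\ge C_1+1$. Since $E^N_{\Phi_0}[\mathcal L(\Phi)(1-\phi)]=E^N_\Phi(1-\phi)$ and $K^2=o(N)$, Lemma \ref{evidence} gives
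\[
E^N_{\Phi_0}\Pi(\cG^c|D_N)\le E^N_{\Phi_0}\phi+e^{-K^2}+e^{C_1K^2}\int_{\cG^c}E^N_\Phi(1-\phi)\,d\Pi(\Phi)\le Ce^{-K^2}.
\]

\smallskip\noindent\emph{The set $\cG$ lies in a small $L^2$ ball.}
For $f\in\cH_b$ and $k\ge1$ we have
\begin{equation}\label{interp}
\|f\|_{L^2(M)}\le C\big(k^{1/2}\|f\|_{-1/2}+k^{-b-1}\|f\|_{\cH_b}\big),
\end{equation}
uniformly in $b\in[0,\alpha]$. To see this, let $H^r(M)$ be the space of restrictions of elements of $H^r(\T^2)$. There is one extension operator that is bounded from $H^r(M)$ to $H^r(\T^2)$ for all $r\in[-1/2,\alpha+1]$, see \cite{Ry}, and by interpolation the bounds are uniform in $r$. Apply it to $f|_M$, split the result at frequency $k$, and use $\|f\|_{H^{-1/2}(M)}\le C\|f\|_{-1/2}$.

Let $\Phi\in\cG$, let $\Phi_1$ be as in the definition of $\cF_b$, and put $f=\Phi_1-\Phi_*$. Recall that $K_b=2^{j_0}K$ and $\delta_b=2^{j_0}\delta$, so that $K_b^{-b}=K_b^{1/2}\delta_b\le CK^{-\alpha}$. By \eqref{approx} and Lemma \ref{local},
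\[
\|f\|_{\cH_b}\le CK,\qquad\|f\|_I\le\|\Phi_1-\Phi\|_I+\|\Phi-\Phi_0\|_I+\|\Phi_0-\Phi_*\|_I\le C\delta .
\]
So \eqref{scalar} and \eqref{interp} with $k=K_b$ give $\|f\|_{L^2(M)}\le CK^{-\alpha}$. Since $b\ge\alpha/2$, we also have $\|\Phi-\Phi_1\|_{L^2(M)}\le AK_b^{1/2}\delta_b\le CK^{-\alpha}$. With \eqref{approx}, this proves $\|\Phi-\Phi_0\|_{L^2(M)}\le CK^{-\alpha}$.
\end{proof}

\subsubsection{Completion of the proof of Theorem \ref{main}}

Put $S_N=\sum_{i\le N}(|Y_i|^2+n)$. Then $-S_N\le\ell_N(\Phi)\le0$ for every $\Phi$, so the posterior has density at most $e^{S_N}$ with respect to $\Pi$. Condition \ref{prior} gives $\int\exp(\|\Phi\|_\infty^4)\,d\Pi<\infty$. By Jensen's inequality,
\[
\int\|\Phi\|_\infty^4\,d\Pi(\Phi|D_N)\le C+S_N .
\]
In particular $\bar\Phi_N$ exists, and for every $N$,
\[
E^N_{\Phi_0}\int\|\Phi-\Phi_0\|^4_{L^2(M)}\,d\Pi(\Phi|D_N)\le CN .
\]
This covers bounded $N$. For large $N$, Theorem \ref{contract} and the Cauchy--Schwarz inequality give
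\[
E^N_{\Phi_0}\int\|\Phi-\Phi_0\|^2_{L^2(M)}\,d\Pi(\Phi|D_N)\le CK^{-2\alpha}+CN^{1/2}e^{-K^2/2}\le CN^{-2\alpha/(2\alpha+3)} .
\]
The bound for $\bar\Phi_N$ follows by Jensen's inequality. \qed

\subsection{The lower bound: proof of Theorem \ref{lower}}

Let $K=N^{1/(2\alpha+3)}$. Fix a real function $0\ne\psi\in C_c^\infty(\R^2)$ and a unit vector $B\in\so(n)$. Choose $p\asymp K^2$ points $x_i$ such that the functions $\psi(K(\cdot-x_i))$ have disjoint supports in a fixed compact subset of $M^{\rm int}$. For $\varpi\in\{0,1\}^p$ put
\[
\Phi_\varpi=\epsilon K^{-\alpha}\sum_{i\le p}\varpi_i\,\psi(K(\cdot-x_i))\,B .
\]
For a small fixed $\epsilon$, all $\Phi_\varpi$ lie in the ball of radius $R$ of $C^\alpha$, and hence in a fixed set $\cS(L)$.

Suppose that $\varpi$ and $\varpi'$ differ in one coordinate, and let $f=\Phi_\varpi-\Phi_{\varpi'}$. Then $\|f\|_{L^2}^2\asymp\epsilon^2K^{-2\alpha-2}$ and, by scaling, $\|f\|_{-1/2}^2\le C\epsilon^2K^{-2\alpha-3}$. On geodesics that meet the support of $f$, $\mu$ is bounded below. So Theorem \ref{stab} and \eqref{scalar} bound the Kullback--Leibler divergence between $P^N_{\Phi_\varpi}$ and $P^N_{\Phi_{\varpi'}}$ by
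\[
\frac N{2\sigma^2}\,d(\Phi_\varpi,\Phi_{\varpi'})^2\le CN\|f\|^2_{-1/2}\le C\epsilon^2 .
\]
By Assouad's lemma \cite[Theorem 2.12]{Ts}, every estimator has mean squared $L^2$ error at least $c\,p\,K^{-2\alpha-2}\asymp N^{-2\alpha/(2\alpha+3)}$ at some $\Phi_\varpi$. \qed

\end{document}
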